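\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
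\newtheorem{setting}[theorem]{Setting}

\title[Mori dream models]{Rationally connected varieties are birational to Mori dream spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rationally connected variety in characteristic zero is
birational to a Mori dream space, which can be chosen of Picard number one.
This answers a question of Krylov in all dimensions. More generally, a variety
is birational to a Mori dream space as soon as the base of its maximal
rationally connected fibration is. The proof rests on a birational Noether
normalisation for Mori fibre spaces which keeps the fibres over all divisors
irreducible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The $\QQ$-factorial projective varieties with finitely generated Cox ring were
named \emph{Mori dream spaces} by Yi Hu and Se\'an Keel \cite{HK}. On such a
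variety the Minimal Model Program can be run for every divisor, and all its
steps are variations of one GIT quotient. In \cite{HM}, Andreas Hochenegger and
Elena Martinengo carry the notion over to smooth Deligne--Mumford stacks. They
show that it survives root constructions and abelian gerbes, and that it
descends to the coarse moduli space. None of these operations changes the
function field. In this article we ask which function fields occur at all.

The main source of Mori dream spaces are the $\QQ$-factorial varieties of Fano
type \cite{BCHM}, and these are rationally connected \cite{Zhang}. Paolo
Cascini and Yoshinori Gongyo asked whether, conversely, every rationally
connected variety is birational to one of Fano type \cite[Question~5.2]{CG}.
Igor Krylov \cite{Krylov} showed that this fails in every dimension from three
on; see also the examples of J\'anos Koll\'ar \cite{KollarCY}. Krylov then
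raised the same question for Mori dream spaces \cite[Rem.~5.7]{Krylov}. Claudio
Fontanari and Diletta Martinelli \cite{FM} gave evidence against it. Using
hypersurfaces studied by John Christian Ottem \cite{Ottem}, they found
rationally connected varieties which are not birational to any Mori dream space
with terminal singularities.

We show that the answer to Krylov's question is nevertheless positive. We say
that a normal projective variety has \emph{rank one} if its divisor class group
is finitely generated of rank one. Such a variety is a Mori dream space.

\begin{maintheorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:rc}]
Let $X$ be a variety of positive dimension over an algebraically closed field
of characteristic zero.
\begin{enumerate}
\item If $X$ is rationally connected, then it is birational to a Mori dream
space of rank one.
\item Let $X\dashrightarrow Z$ be a rationally connected fibration. If $Z$ is
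birational to a Mori dream space, then so is $X$. If $Z$ is birational to a
variety of rank one, then so is $X$.
\end{enumerate}
\end{maintheorem}

By \cite{FM}, the model cannot be terminal in general. We have no control over
its singularities beyond normality and $\QQ$-factoriality. In particular, we do
not claim that it is the coarse moduli space of a smooth stack as in \cite{HM}.

The Minimal Model Program reduces the Main Theorem to the case of a Mori fibre
space. There we prove the following form of Noether normalisation.

\begin{theorem*}[Theorem~\ref{thm:cover}]
Let $X\to Z$ be a Mori fibre space over a $\QQ$-factorial base of positive
dimension. Then $X$ is birational over $Z$ to a normal variety $Y$ which is
finite over a split projective bundle on $Z$, and whose fibres over all points
of codimension one are irreducible.
\end{theorem*}

The known relative versions of Noether normalisation assume that certain Picard
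groups are torsion, as they are over rings of integers; see \cite{CMPT} and
\cite[Thm.~8.1]{GLL}. This is far from true in our setting. If the fibres have
dimension $d$, then $d+1$ general forms have a common zero over some divisors
of $Z$, and each of these zeros produces an unwanted divisor class. We remove
them by \emph{moves}, which raise one form to a power and add multiples of the
others. In Section~\ref{sec:rows} we show that the coefficients of a move may
have poles along all but finitely many divisors of $Z$ without doing harm. By
weak approximation, the problem then becomes local on $Z$. In
Section~\ref{sec:local} we solve the local problem. We slide the common zero
along a rational curve until it becomes a complete intersection, and then we
divide it out. Section~\ref{sec:global} combines the two steps.

Several of the tools are classical. Moves are a graded analogue of the
operations on unimodular rows, as used for instance in \cite{Suslin}. The
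description of models through extensions of Gauss valuations is familiar for
curves \cite{GMP}, and Lemma~\ref{lem:curve} uses linkage \cite{PS}. We also
rely on one recent preprint, in which Zheng Xu \cite{Xu} shows that the smooth
locus of a klt Fano variety is rationally connected. It enters only in
Lemma~\ref{lem:anchored}, and is needed there only for singular fibres.

\subsection*{Notation and Conventions}
We work over an algebraically closed field $\kk$ of characteristic zero. A
variety is \emph{rationally connected} if its smooth projective models are. A
\emph{rationally connected fibration} is a dominant rational map whose
geometric generic fibre is integral and rationally connected. On a projective
scheme with a very ample line bundle $H$, a \emph{form} of degree $m$ is a
global section of $H^m$, and $V(\,\cdot\,)$ denotes the scheme of common zeros.
In local computations we trivialise $H$. A finite set of smooth points on a
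curve is identified with the reduced divisor it defines.

\section{Preliminaries}

\subsection{Mori dream spaces}

A \emph{Mori dream space} is a normal $\QQ$-factorial projective variety $Y$
whose class group and Cox ring are finitely generated. Equivalently, $\Cl(Y)$
is finitely generated, and for some Cartier divisors $L_1,\dots,L_r$ forming a
basis of $\Cl(Y)_\QQ$ the ring $\bigoplus_{m\in\ZZ^r}H^0(Y,\sum m_iL_i)$ is
finitely generated; see \cite[Prop.~2.9]{HK}. The projectivisation of a sum of
line bundles on $Y$ is again a Mori dream space, since its Cox ring is a
polynomial ring over that of $Y$.

\begin{lemma}\label{lem:finite}
Let $\pi\colon Y\to P$ be a finite surjective morphism from a normal variety to
a Mori dream space. If $\Cl(Y)$ is finitely generated and
$\pi^*\colon\Cl(P)_\QQ\to\Cl(Y)_\QQ$ is surjective, then $Y$ is a Mori dream
space.
\end{lemma}

\begin{proof}
The map $\pi^*$ is bijective, so $Y$ is $\QQ$-factorial. Choose $L_i$ on $P$ as
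above. The torsion free sheaf $\pi_*\OO_Y$ embeds into a finite sum of line
bundles of the form $\OO(\sum m_iL_i)$. Hence the ring of sections of the
$\pi^*L_i$ is a submodule of a finite free module over the noetherian ring of
sections of the $L_i$.
\end{proof}

\subsection{Mori fibre spaces}

A \emph{Mori fibre space} is the contraction $X\to Z'$ of a $K_X$-negative
extremal ray on a terminal $\QQ$-factorial projective variety, with
$\dim Z'<\dim X$.

\begin{proposition}[{\cite[Cor.~1.3.3]{BCHM}}]\label{prop:mmp}
Let $X\to Z$ be a surjective morphism of projective varieties with uniruled
general fibres, where $X$ is smooth and $Z$ is normal. Then $X$ is birational
over $Z$ to a Mori fibre space $X'\to Z'$ over $Z$.
\end{proposition}

\begin{setting}\label{setting}
Let $Z$ be a normal projective variety of positive dimension, let $Z'\to Z$ be
a birational morphism, and let $X\to Z'$ be a Mori fibre space. Put $K=\kk(Z)$.
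Let $F$ be the generic fibre, let $d=\dim F$, and fix a very ample line bundle
$H$ on $X$.

A \emph{place} $v$ is a point of codimension one of $Z$. We use the same letter
for its closure and for its valuation. Its local ring is $\fo_v$, and $K_v$ is
the completion of $K$. Note that $Z'\to Z$ is an isomorphism near every place.
\end{setting}

\begin{lemma}\label{lem:mfs}
We have $\Cl(F)_\QQ=\QQ H$, and the fibre $X_v$ over every place $v$ is
irreducible.
\end{lemma}

\begin{proof}
By \cite[Thm.~3.7]{KM}, a $\QQ$-divisor on $X$ which is trivial on the
contracted ray is $\QQ$-linearly equivalent to a pullback from $Z'$. This gives
the first claim. It applies also to the closure $D$ of a component of $X_v$, so
some multiple of $D$ differs from a pullback by the divisor of a function. This
function has neither zeros nor poles on $F$, so it lies in $K$. Hence $D$
contains $X_v$.
\end{proof}

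\subsection{Rational curves}

\begin{proposition}[{\cite{Xu}, \cite[Thm.~IV.3.9]{Kollar}}]\label{prop:xu}
Let $F$ be a klt Fano variety of dimension at least three over an algebraically
closed field of characteristic zero. Its smooth locus has a dense open subset
$U$ such that any finitely many points of $U$ lie on a smooth complete rational
curve contained in the smooth locus.
\end{proposition}

Indeed, by \cite[Thm.~1.1 and its corollary]{Xu} the smooth locus is rationally
connected, that is, it contains a very free rational curve. The second
reference deduces the statement for any smooth variety with this property.

\begin{definition}\label{def:anchored}
Let $F$ be a projective variety of dimension $d\geq2$ over a field $\kappa$,
with a very ample line bundle $H$. A smooth $\kappa$-point $p$ is
\emph{anchored} if the following data exist over $\kappa$.
\begin{enumerate}
\item A curve $R\cong\PP^1$ in the smooth locus, which contains $p$ and a set
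$Q$ of $\delta\geq1$ further $\kappa$-points.
\item A rational function $\varphi$ on $R$ with divisor $\delta p-Q$, such that
all zeros of $\varphi-1$ are $\kappa$-points.
\item Forms $e_0,\dots,e_{d-1}$ of positive degree, such that
$B=V(e_1,\dots,e_{d-1})$ is a smooth curve near $Q$ and $B\cap V(e_0)$ is the
divisor $\mu Q$ for some $\mu\geq1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:anchored}
In Setting~\ref{setting}, let $d\geq2$. Then all closed points of a dense open
subset of $F_{\bar K}$ are anchored.
\end{lemma}

\begin{proof}
The variety $F_{\bar K}$ is terminal and Fano. Condition (2) is automatic over
$\bar K$. If $d\geq3$, take $p\in U$ as in Proposition~\ref{prop:xu}. Choose
general forms $e_i$ of degree one. Their common zeros form a reduced set
$Q\subset U\setminus\{p\}$, and the proposition provides $R$.

If $d=2$, we have a smooth del Pezzo surface, and $H$ is proportional to the
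anticanonical class by Lemma~\ref{lem:mfs}. Let $E$ be a smooth anticanonical
curve. It is elliptic, so for infinitely many $q\in E$ a multiple of $q$ is cut
out by a section of some $H^l|_E$. For $l$ large and divisible, this section
extends to a form $e_1$ with non-zero differential at $q$, and some form $e_0$
defines a multiple of $E$. So (3) holds for $Q=\{q\}$. The surface is a blow-up
of $\PP^2$ or is $\PP^1\times\PP^1$. In the first case take $p\neq q$ outside
the exceptional curves and join them by the strict transform of a line. In the
second case take $q$ outside the two rulings through $p$ and use a smooth curve
of bidegree $(1,1)$.
\end{proof}

\section{Rows and Gauss valuations}\label{sec:rows}

We work in Setting~\ref{setting}. Let $A=\bigoplus_{m\geq0}H^0(F,H^m)$ and let
$\KK$ be its field of fractions. A \emph{row} is a tuple $h=(h_0,\dots,h_d)$ of
forms of positive degree without common zero on $F$. Then $A$ is finite over
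the polynomial ring $K[h]$, and a comparison of Hilbert series gives
\begin{equation}\label{eq:degree}
[\KK:K(h)]=(H^d\cdot F)\prod_i\deg h_i .
\end{equation}
For a place $v$ and $w\in\QQ^{d+1}$, the \emph{Gauss valuation} $v_w$ of $K(h)$
is given by
\[
v_w\Big(\sum_\alpha c_\alpha h^\alpha\Big)=\min_\alpha\,\big(v(c_\alpha)+w\cdot\alpha\big).
\]

\begin{definition}
The row $h$ is \emph{good at $v$ with weight $w$} if $v_w$ has only one
extension to $\KK$. It is \emph{good at $v$} if this holds for some $w$.
\end{definition}

The valuation $v_w$ is discrete and $\KK/K(h)$ is separable. So a given
extension is the only one precisely when its local degree, which is the product
of ramification index and residue degree, equals $[\KK:K(h)]$.

\begin{lemma}\label{lem:gauss}
Let $h$ be good at $v$ with weight $w$, and let $u$ be the extension of $v_w$.
\begin{enumerate}
\item For $c\in K^*$ and $M\geq1$, replace $h_j$ by $ch_j^M$ and $w_j$ by
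$v(c)+Mw_j$. The new row is good at $v$ with the new weight.
\item Let $h'$ be a row with $\deg h_i'=\deg h_i$ and $u(h_i'-h_i)>w_i$ for all
$i$. Then $h'$ is good at $v$ with weight $w$. In particular, being good at $v$
is an open condition in the $v$-adic topology.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the new row $h'$. Its Gauss valuation is the restriction of $v_w$. For
$x_i\in K(h')$ we have $v_w(\sum_{i<M}x_ih_j^i)=\min_i v_w(x_ih_j^i)$. So
$v_w$ has local degree $M$ over $K(h')$, and is the only extension to $K(h)$.

(2) For every non-zero polynomial $\Phi$ over $K$ we have
$u(\Phi(h')-\Phi(h))>u(\Phi(h))$. Hence $u$ restricts to the Gauss valuation of
weight $w$ on $K(h')$. Moreover, $K(h)$ and $K(h')$ have the same value group,
and the same residue field inside that of $u$. The two local degrees therefore
agree, and the two global degrees agree by \eqref{eq:degree}.
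\end{proof}

We call $h$ \emph{free at $v$} if its entries extend to forms on
$X\times_Z\Spec\fo_v$ and have no common zero there. Every row is free at all
but finitely many places.

\begin{lemma}\label{lem:free}
Let $h$ be free at $v$.
\begin{enumerate}
\item The row $h$ is good at $v$ with weight zero.
\item Suppose that the scheme $V(h_i)\cap X_v$ is integral, and let $N\geq1$.
Then $h$ is good at $v$ with the weight given by $w_i=N$ and $w_j=0$ for
$j\neq i$. The extension $u_N$ of $v_w$ is non-negative on all forms defined
over $\fo_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cA$ be the ring of forms over $\fo_v$ and let $t$ be a uniformiser. The
ring $\cA$ is normal and finite over $\fo_v[h]$. Outside the zero set of
$\cA_+$, its spectrum is a $\mathbb G_m$-bundle over $X\times_Z\Spec\fo_v$.

(1) The extensions of the Gauss valuation of weight zero correspond to the
primes of $\cA$ over $t\fo_v[h]$. These are the minimal primes of $t\cA$, which
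correspond to the components of $X_v$. By Lemma~\ref{lem:mfs} there is only
one.

(2) By assumption there is only one prime $\mathfrak p$ of $\cA$ over
$\mathfrak q=(t,h_i)\subset\fo_v[h]$, and $\cA_{\mathfrak p}$ is regular with
parameters $t,h_i$. By Nakayama's lemma,
$[\kappa(\mathfrak p):\kappa(\mathfrak q)]\geq[\KK:K(h)]$. Let $u_N$ be the
monomial valuation of $\cA_{\mathfrak p}$ with $u_N(t)=1$ and $u_N(h_i)=N$. It
extends $v_w$. The two residue fields are the purely transcendental extensions
$\kappa(\mathfrak p)(h_i/t^N)$ and $\kappa(\mathfrak q)(h_i/t^N)$. So the
residue degree of $u_N$ is at least $[\KK:K(h)]$, and there is no other
extension.
\end{proof}

The following definition makes sense over any extension field of $K$.

\begin{definition}
Let $h$ be a row, and let $M\geq1$ satisfy $M\deg h_j\geq\deg h_i$ for all $i$.
A \emph{move of type $(j,M)$} replaces $h_j$ by
\[
c\,\Big(h_j^M+\sum_{i\neq j}a_ih_i\Big),
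\]
where $c$ is a non-zero scalar and $a_i$ is a form of degree
$M\deg h_j-\deg h_i$. The result is again a row.
\end{definition}

We call a form on $F$ \emph{prime} if its zero scheme is geometrically
integral.

\begin{proposition}\label{prop:approx}
Let $d\geq2$, let $T$ be a finite set of places, and let $h$ be a row which is
good outside $T$. Suppose that $h_i$ is prime for $i\neq j$. For each $v\in T$,
let $h^{(v)}$ be obtained from $h$ by a move of type $(j,M)$ over $K_v$. Then
there are rows over $K$ which have prime entries, are good outside $T$, and are
arbitrarily close to $h^{(v)}$ at every $v\in T$.
\end{proposition}

\begin{proof}
The forms $h_j^M$ and $a_ih_i$ span a linear system without base points, and it
defines a finite morphism. By Bertini's theorem \cite[Thm.~6.3]{Jouanolou}, the
form $h_j^M+\sum a_ih_i$ is prime for all $(a_i)$ in a dense open set $\Omega$.

First replace $h_j$ by $h_j^M$. By Lemma~\ref{lem:gauss}(1), the row remains
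good outside $T$. Now we add the terms $a_ih_i$ one at a time and keep this
property. Suppose that it is the turn of the index $i$. Since $h_i$ is prime,
Lemma~\ref{lem:free}(2) applies to the current row at all places outside a
finite set $\Sigma\supset T$. By weak approximation, we can choose $a_i$ over
$K$ close to the given coefficient at each $v\in T$, and close to zero at each
$v\in\Sigma\setminus T$. Such choices are Zariski dense. So we can also arrange
that the coefficients chosen so far extend to a point of $\Omega$.

At $v\in\Sigma\setminus T$ the new row is good by Lemma~\ref{lem:gauss}(2). At
$v\notin\Sigma$ the form $a_i$ may have a pole, say of order $b$. Apply
Lemma~\ref{lem:free}(2) with $N>b$. Then $u_N(a_ih_i)\geq N-b>0=w_j$, so again
the new row is good by Lemma~\ref{lem:gauss}(2).

Finally, we approximate the scalars $c$ and use Lemma~\ref{lem:gauss}(1).
\end{proof}

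\section{Removal of a common zero}\label{sec:local}

In this section $\fo$ is a complete discrete valuation ring with uniformiser
$t$ and residue field $\kappa$ of characteristic zero. Let $\cF$ be a flat
projective $\fo$-scheme with a very ample line bundle $H$. We assume that its
special fibre $\bar F$ is geometrically integral and Cohen--Macaulay of
dimension $d\geq2$, and that all forms on $\bar F$ lift to $\cF$. A bar denotes
reduction modulo $t$.

All rows will consist of forms on $\cF$ without common zero on the generic
fibre. Moves are taken over the field of fractions of $\fo$. We reorder the
entries of a row whenever this is convenient.

\begin{definition}
Let $S$ be a finite set of smooth $\kappa$-points of $\bar F$. A row $h$ is
\emph{centred at $S$} if
\begin{enumerate}
\item $V(\bar h_1,\dots,\bar h_d)$ is finite, and is reduced at the points of
$S$;
\item $V(h_0,\dots,h_d)\subset\cF$ has support $S$, and has the same length at
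all these points.
\end{enumerate}
It is \emph{simple at $p$} if it is centred at $\{p\}$ for every ordering of
its entries.
\end{definition}

In this situation $V(h_1,\dots,h_d)$ is a section of $\cF$ near each point of
$S$, and the length in (2) is the valuation of $h_0$ on that section. Being
simple depends only on $\bar h$. Our aim is the following result.

\begin{theorem}\label{thm:local}
A row which is centred at a single anchored point can be transformed, by
finitely many moves, into a row without common zero on $\cF$.
\end{theorem}

\subsection{Moves which keep the centre}

\begin{lemma}\label{lem:idle}
Let $h$ be centred at $\{p\}$. For every $M$ with $M\deg h_0\geq\deg h_i$ for
all $i$, some move of type $(0,M)$ produces a row which is simple at $p$. In
particular, a row simple at $p$ can be kept so by a move of any given type.
\end{lemma}

\begin{proof}
Take $k=h_0^M+\sum a_ih_i$ with forms $a_i$ on $\cF$ whose reductions are
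general. The differentials of $\bar h_1,\dots,\bar h_d$ at $p$ form a basis, so
the differential of $\bar k$ at $p$ is general. There is no other point at
which all these $\bar k$ vanish. So on each curve defined by $d-1$ of the forms
$\bar h_1,\dots,\bar h_d$, the form $\bar k$ has finitely many zeros, and its
zero at $p$ is simple.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $h$ be centred at $S\neq\emptyset$. Put
\[
\Pi=V(\bar h_1,\dots,\bar h_d),\qquad \Gamma=V(\bar h_2,\dots,\bar h_d).
\]
Let $W\subset\bar F$ be a closed subscheme with $W\cap\Pi=S$ as sets. Let
$M\gg0$, and let $s$ be a section of $H^{M\deg h_0}$ on $W$ which vanishes at
$S$.
\begin{enumerate}
\item A move of type $(0,M)$ replaces $h_0$ by a form $k$ with $\bar k|_W=s$
and $k\equiv h_0^M$ modulo $(h_1,\dots,h_d)$ on $\cF$. The possible $\bar k$
form an affine space. A general one does not vanish at finitely many given
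points of the scheme $\bar F\setminus W$. Its differential at a point of $S$
can be changed by any covector conormal to $W$.
\item If $\Gamma\cap V(\bar k)$ is finite and is reduced at $S$, then
$(h_1,\dots,h_d,k)$ is centred at $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\Pi$ is reduced at $S$, the scheme $W\cup\Pi$ is the disjoint union of $W$
and $\Pi\setminus S$. For large $M$ we can therefore prescribe $\bar k|_W=s$
and $\bar k|_\Pi=\bar h_0^M$. Then $\bar k=\bar h_0^M+\sum\bar a_i\bar h_i$,
and we lift the $\bar a_i$. The form $\bar h_0$ has no zero on
$\Pi\setminus S$, and the ideal sheaf of $W\cup\Pi$ is generated by forms of
any large degree. This gives (1). Part (2) follows from
$V(h_1,\dots,h_d,k)=V(h_1,\dots,h_d,h_0^M)$.
\end{proof}

We call the passage from $h$ to $(h_1,\dots,h_d,k)$ a \emph{shift}. After two
general shifts with $W=S$, the last two entries of the row are general in the
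sense of (1). By further shifts we now arrange that $d-1$ entries define a
curve on which the centre satisfies a useful linear equivalence.

\begin{lemma}\label{lem:curve}
Let $p\in\bar F$ be anchored, with data as in Definition~\ref{def:anchored}.
Let $h$ be centred at $S$, where $S=\{p\}$ or $S=Q$. Then finitely many shifts
lead to a row $(g',g,k_1,\dots,k_{d-1})$, centred at $S$, such that the curve
$C=V(\bar k_1,\dots,\bar k_{d-1})$ has the following property.
\begin{enumerate}
\item If $S=\{p\}$, then $C$ contains $Q$ as a set of smooth points, $\bar g$
has no zero on $Q$, and $n\delta p\sim nQ$ on $C$ for some $n\geq1$.
\item If $S=Q$, then $\OO_C(rQ)\cong H^l|_C$ for some $r,l\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\bar h_{d-1}$ and $\bar h_d$ are general. We perform $d-1$
shifts, producing $k_1,\dots,k_{d-1}$, so that $g'=h_{d-1}$ and $g=h_d$ in the
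end. The schemes of Lemma~\ref{lem:shift} at the $j$-th shift are
\begin{align*}
\Pi_j&=V(\bar h_j,\dots,\bar h_d,\bar k_1,\dots,\bar k_{j-1})
   \subset V(\bar h_{d-1},\bar h_d),\\
\Gamma_j&=V(\bar h_{j+1},\dots,\bar h_d,\bar k_1,\dots,\bar k_{j-1})
   \subset V(\bar h_d).
\end{align*}

(1) By generality, $\bar h_d|_R$ has a simple zero at $p$ and no zero on $Q$,
and $p$ is the only point of $R\cap V(\bar h_{d-1},\bar h_d)$. So we can take
$W=V(I_R^2)$ in every shift. With $\cN=I_R/I_R^2$ and $m_j=\deg k_j$, we
prescribe
\[
\bar k_j|_W=\nu_j\in H^0(R,\cN\otimes H^{m_j}).
\]
For $j\leq d-2$ we take $\nu_j$ general. The bundle $\cN$ has rank $d-1$ and
$R$ is a curve, so $\nu_1,\dots,\nu_{d-2}$ are independent at every point. As
$m_{d-1}$ is large and $R\cong\PP^1$, we can then choose $\nu_{d-1}$ such that
the divisor $\Delta$ of $\nu_1\wedge\dots\wedge\nu_{d-1}$ is any given
effective divisor of the correct degree $\ell>0$. Take $n$ with
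$0\leq n\delta-\ell<\delta$. Let $\Delta$ be the divisor of zeros of
$\varphi^n-1$, minus $n\delta-\ell$ of the zeros of $\varphi-1$, counted with
multiplicity. It is defined over $\kappa$ and avoids $p$ and $Q$.

We check the hypothesis of Lemma~\ref{lem:shift}(2). Since
$\Gamma_j\subset V(\bar h_d)$, the curve $R$ is not a component of $\Gamma_j$,
and $T_p\Gamma_j\neq T_pR$. So a general $\bar k_j$ has finitely many zeros on
$\Gamma_j$, and $\nu_j(p)$ is non-zero on $T_p\Gamma_j$. For $j\leq d-2$ the
latter holds by generality. For $j=d-1$ it holds because the $\nu_i(p)$ span
the conormal space of $R$ and the first $d-2$ of them vanish on
$T_p\Gamma_j$.

Near a point of $R$, write the $\bar k_j$ in terms of $d-1$ generators of
$I_R$, and let $\lambda$ be the determinant of the matrix of coefficients. Then
$\lambda I_R\subset I_C$ by Cramer's rule, and $\lambda|_R$ is an equation of
$\Delta$. Thus $C$ coincides with $R$ near $R\setminus\Delta$, and $\lambda$ is
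zero on the scheme $C\setminus R$. Define $\psi=\varphi^n$ on
$R\setminus\Delta$ and $\psi=1$ on $C\setminus R$. Near a point of $\Delta$ we
have $\varphi^n-1=(\lambda y)|_R$ for some regular function $y$, and the unit
$1+\lambda y$ extends $\psi$. So $\psi$ has divisor $n(\delta p-Q)$ on $C$.

(2) Put $D=V(\bar h_{d-1},\bar h_d)\setminus Q$ and
\[
B_j=V(\bar k_1,\dots,\bar k_j,e_{j+1},\dots,e_{d-1}),
\]
so that $B_0=B$ and $B_{d-1}=C$. By generality, the differential of $\bar h_d$
is non-zero on $T_qB$ for all $q\in Q$. We choose the $k_j$ such that the
following hold.
\begin{itemize}
\item[(a)] The scheme $B_j$ is a smooth curve near $Q$ with the same tangent
lines as $B$, and $B_j\cap V(e_j)$ is the divisor $\mu_jQ$ for some
$\mu_j\geq1$.
\item[(b)] For $j\leq i\leq d-1$, the set
$D\cap V(\bar k_1,\dots,\bar k_j,e_{i+1},\dots,e_{d-1})$ has dimension at most
$i-j-1$. In particular, $D\cap B_j=\emptyset$.
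\end{itemize}
For $j=0$, (a) is part of the definition. It implies that
$V(e_{i+1},\dots,e_{d-1})$ has dimension $i+1$, so (b) follows from the
generality of $\bar h_{d-1}$ and $\bar h_d$.

Assume (a) and (b) for $j-1$. Then $B_{j-1}\cap\Pi_j=Q$. We take $W=B_{j-1}$
and $s=e_{j-1}^a$ for a large and divisible $a\geq2$, and we choose $\bar k_j$
general. Its differential at $q\in Q$ is a general covector vanishing on
$T_qB$. So it is non-zero on $T_q\Gamma_j\neq T_qB$, and $B_j$ is smooth at $q$
with tangent line $T_qB$. Every component of $B_{j-1}$ meets $V(e_{j-1})$,
hence passes through $Q$, and hence is not contained in $V(\bar h_d)$. So
$B_{j-1}$ and $\Gamma_j$ have no common component, and
Lemma~\ref{lem:shift}(2) applies. The scheme
\[
B_j\cap V(e_j)=B_{j-1}\cap V(\bar k_j)
\]
has support $Q$ and length $a\mu_{j-1}$ at each point, which gives (a).
Finally, $D$ is disjoint from $W$. So $\bar k_j$ vanishes on no component of
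the sets in (b) for $j-1$, which gives (b) for $j$.
\end{proof}

\subsection{Moves which change the centre}

\begin{proposition}\label{prop:slide}
Let $(g',g,k_1,\dots,k_{d-1})$ be centred at $S\neq\emptyset$, and put
$C=V(\bar k_1,\dots,\bar k_{d-1})$. Let $S'$ be a finite set of $\kappa$-points
of $C$ at which $C$ and $\bar F$ are smooth and $\bar g$ does not vanish.
Suppose that one of the following holds, with positive integers $r,c,l$:
\begin{enumerate}
\item $S'\neq\emptyset$ and $rS\sim cS'$ on $C$;
\item $S'=\emptyset$ and $\OO_C(rS)\cong H^l|_C$.
\end{enumerate}
Then four moves lead to a row centred at $S'$.
\end{proposition}

\begin{proof}
Put $l=0$ in case (1) and $c=0$ in case (2). Then $\OO_C(rS-cS')\cong H^l|_C$
in both cases. The $k_j$ will not change, and we work on
$\cC=V(k_1,\dots,k_{d-1})$. As $\bar F$ is Cohen--Macaulay, so is the curve
$C$, and $\cC$ is flat over $\fo$. Sections of large degree on $\cC$ extend to
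$\cF$.

\emph{Step 1: a form through $S$ and $S'$.} Apply Lemma~\ref{lem:shift} to the
subscheme $W=2S+2S'$ of $C$. It replaces $g'$ by a form $f$ with
\[
\dv(\bar f|_C)=S+S'+E,
\]
where $E$ is an effective Cartier divisor disjoint from $S\cup S'$. We take
$\deg f$ so large that $\OO_C(E)$ is globally generated and
$H^1(C,\OO_C(E))=0$. The row $(g,k_1,\dots,k_{d-1},f)$ is centred at $S$. So on
$\cC\cap V(f)$, the form $g$ has one and the same valuation $\omega\geq1$ at
all points of $S$, and it is a unit elsewhere. Fix a sufficiently large
multiple $N$ of $r\deg f$, and put $m=r\deg f+N\omega l$.

\emph{Step 2: lifting the linear equivalence.} At the points of $S\cup S'$ the
curve $\cC$ is smooth over $\fo$, with coordinate $f$. Lift these points to
sections $\tilde S$ and $\tilde S'$, such that $f$ has valuation $1+N\omega$ on
$\tilde S$ and valuation $1$ on $\tilde S'$.

In the semilocal ring of $\cC$ at $E$, choose a finite $\fo$-submodule
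$\Lambda$ which maps onto $\OO_E$. For $y\in\Lambda$, the equation $f=ty$
defines a relative Cartier divisor $E_y$ on $\cC$ with special fibre $E$. The
line bundle
\[
\cL_y=\OO_\cC\big(r(\tilde S+\tilde S'+E_y)+N\omega(r\tilde S-c\tilde S')\big)\otimes H^{-m}
\]
is trivial on $C$. We claim that it is trivial on $\cC$ for some $y$ which is a
unit.

Suppose that $\cL_y$ is trivial modulo $t^j$. Its class modulo $t^{j+1}$ then
comes from $H^1(C,\OO_C)$. Replacing $y$ by $y+t^{j-1}\epsilon$ multiplies the
equation of $E_y$ by $1-t^j\bar\epsilon/\bar f$ modulo $t^{j+1}$. So it changes
this class by $\pm r\,\partial(\bar\epsilon/\bar f)$, where
\[
H^0(C,\OO_C(E))\longrightarrow H^0(E,\OO_E(E))
\xrightarrow{\ \partial\ }H^1(C,\OO_C)\longrightarrow0
\]
is exact. Hence we can make the bundle trivial modulo $t^{j+1}$. We start with
$j=1$ and $y=0$. In this first step the solutions $\bar\epsilon/\bar f$ form a
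coset of the image of $H^0(C,\OO_C(E))$. As $\OO_C(E)$ is globally generated
and $\kappa$ is infinite, we can take $\epsilon$ to be a unit. The successive
choices converge in $\Lambda$ to a unit $y$. Then $\cL_y$ is trivial modulo
every power of $t$, hence trivial by the theorem on formal functions.

Put $\tilde\Pi=\tilde S+\tilde S'+E_y$. We have found a rational section
$\sigma$ of $H^m$ on $\cC$ with
\[
\dv\sigma=r\tilde\Pi+N\omega(r\tilde S-c\tilde S').
\]

\emph{Step 3: the second move.} Put $\tau=1+N\omega$ on $\tilde S$, and
$\tau=1$ on the rest of $\tilde\Pi$. On the scheme $\tilde\Pi$, both $f$ and
$tg^N$ are equal to $t^\tau$ times a unit. For $g$ on $\tilde S$, this holds
because $\tilde S$ agrees with the zeros of $f$ modulo $t^{\omega+1}$. So there
is a form $e$ of degree $N\deg g-\deg f$, invertible on $\tilde\Pi$, such that
\[
f'=tg^N-ef
\]
vanishes on $\tilde\Pi$. Here we use that forms of this degree surject onto the
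sections over $\tilde\Pi$. By Nakayama's lemma this can be checked on the
special fibre of $\tilde\Pi$, which does not depend on $N$.

We replace $g$ by $f'$. Every component of $C$ meets $V(\bar f)$, so $\bar e$
has finitely many zeros on $C$. As $\bar f'=-\bar e\bar f$, we obtain a
disjoint union
\[
\dv(f'|_\cC)=\tilde\Pi+\Pi',
\]
where $\Pi'$ has special fibre $\dv(\bar e|_C)$. Put $\tau=0$ on $\Pi'$. Then
$f$ is $t^\tau$ times a unit on all of $\cC\cap V(f')$.

\emph{Step 4: the third move.} Put $a=cN\omega-r+1$ in case (1) and $a=2$ in
case (2), so that $a\geq2$. The section $s=\sigma f'^a$ is regular on $\cC$ and
has the same zeros as $f'$. Up to a unit, it equals $f'$ at the points of $S'$,
and $f'^{\,a+r\tau}$ at the other closed points of $\cC\cap V(f')$. Its degree
$m+aN\deg g$ is of the form $r\rho\deg f$ for a positive integer $\rho$.

The divisor of $s/f'$ is $G+(a-1)\Pi'$, where $G$ is supported on $\tilde\Pi$.
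We have $H^1(\cC,\OO((a-1)\Pi'))=0$, because this bundle restricts to a large
power of $H$ on $C$. So the restriction to $G$ of a section $z$ of degree
$\deg(s/f')$ on $\cC$ can be prescribed arbitrarily. At each closed point of
$\tilde\Pi$ write $f^{r\rho}=\epsilon\,t^{r\rho\tau}+f'x$ with a unit
$\epsilon$, and choose $z$ equal to $-x$ on $G$. Then
$f^{r\rho}+f'z\equiv\epsilon\,t^{r\rho\tau}$ modulo $s$ at these points. At the
closed points of $\Pi'$, the section $f^{r\rho}+f'z$ is a unit. Now put
\[
f''=s+t^{a\rho}\,(f^{r\rho}+f'z).
\]
Since $f'$ divides $s$, a move replaces $f$ by a form which restricts to $f''$
on $\cC$. We use the same letter for it. The scheme $\Pi''=\cC\cap V(f'')$ is
finite and flat over $\fo$, and it has the same closed points as
$\cC\cap V(f')$. At each of them there are units $\epsilon_1,\epsilon_2$ with
\begin{equation}\label{eq:binomial}
f''=
\begin{cases}
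\epsilon_1f'^{\,a+r\tau}+\epsilon_2\,t^{\rho(a+r\tau)}&\text{outside }S',\\
\epsilon_1f'+\epsilon_2\,t^{\rho(a+r)}&\text{at }S'.
\end{cases}
\end{equation}

\emph{Step 5: the fourth move.} Let $M$ be large and divisible by all the
numbers $a+r\tau$. By \eqref{eq:binomial}, the restriction of $f'^M$ to $\Pi''$
is $t^{\rho M}$ times a unit at all closed points outside $S'$. At a point of
$S'$ the scheme $\Pi''$ is a section, on which $f'^M$ has valuation
$\rho M(a+r)$. So $t^{-\rho M}f'^M$ is regular on $\Pi''$, and it extends to a
form $g''$ on $\cF$. For large $M$, the difference $t^{\rho M}g''-f'^M$ lies in
the ideal $(k_1,\dots,k_{d-1},f'')$. Thus a move replaces $f'$ by $g''$.

The common zeros of $(g'',k_1,\dots,k_{d-1},f'')$ are the points of $S'$, each
with length $\rho M(a+r-1)$. So this row is centred at $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let the row be centred at the anchored point $p$. By Lemma~\ref{lem:curve}(1)
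and Proposition~\ref{prop:slide}(1), we reach a row centred at $Q$. By
Lemma~\ref{lem:curve}(2) and Proposition~\ref{prop:slide}(2), we then reach a
row centred at the empty set.
\end{proof}

\section{Construction of Mori dream models}\label{sec:global}

\subsection{Rows which are good everywhere}

We return to Setting~\ref{setting}. Our first task is to find a row whose
common zeros are all of the kind treated in Section~\ref{sec:local}. Some care
is needed, because the data of Definition~\ref{def:anchored} have to exist over
the residue field of the place.

\begin{lemma}\label{lem:start}
Let $d\geq2$. There are a row $h$ with prime entries and a finite set $T$ of
places with the following properties. The row is good outside $T$. For each
$v\in T$, the assumptions of Section~\ref{sec:local} hold for $X$ over the
completion of $\fo_v$, and $h$ is simple at an anchored point of $X_v$.
\end{lemma}

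\begin{proof}
Choose general $h_1,\dots,h_d\in H^0(X,H)$. They are prime on $F$. Their common
zero scheme $\Pi\subset X$ is irreducible of dimension $\dim Z$ and dominates
$Z$, so its fibre over every place is finite. Its generic fibre $\Pi_K$ is
\'etale over $K$, and its geometric points are anchored by
Lemma~\ref{lem:anchored}. Take a finite extension $K'/K$, say of degree $n$,
such that $\Pi_{K'}$ consists of anchored $K'$-points.

By spreading out, there is an open set $U\subset Z$, the complement of an ample
divisor, with the following properties.
\begin{itemize}
\item The family $X_U\to U$ is flat with geometrically integral Cohen--Macaulay
fibres, and the modules of forms commute with base change.
\item Both $\Pi_U$ and the normalisation $U'$ of $U$ in $K'$ are finite \'etale
over $U$.
\item The scheme $\Pi'=\Pi_U\times_UU'$ is a disjoint union of sections over
$U'$, and these are anchored in every fibre over $U'$.
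\end{itemize}
Let $\Sigma$ be the finite set of places outside $U$. Choose $b\in\OO(U)$ with
a pole at each of them. Choose $g\in H^0(X,H)$ such that $(g,h_1,\dots,h_d)$ is
free at each of them. Fix $m$ so large that every section of $H^{mn}$ on
$\Pi_U$ extends to $X_U$, and that every form of degree $mn$ on $F$ which
vanishes on $\Pi_K$ lies in $(h_1,\dots,h_d)$.

As $\Pi'$ is affine, there is a finite-dimensional $\kk$-subspace
$\Theta\subset H^0(\Pi',H)$ on which any two distinct closed points impose
independent conditions. For large $N$ and general $\theta\in\Theta$, put
\[
\xi=b^Ng+\theta\in H^0(\Pi',H).
\]
It vanishes on no component of $\Pi'$. By a dimension count, the pairs of
distinct zeros of $\xi$ have codimension at least two in $\Pi'\times_U\Pi'$. So
over any place of $U$, at most one geometric point of $\Pi'$ is a zero of
$\xi$. Let $h_0$ be a form on $X_U$ which extends $\Nm_{\Pi'/\Pi_U}(\xi)^m$.
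Then $(h_0,\dots,h_d)$ is a row.

Let $T$ be the finite set of places of $U$ over which $\xi$ has a zero. At the
other places of $U$ the row is free, hence good. Over $v\in T$, the unique zero
of $\xi$ is rational over the residue field $\kappa(v)$. It therefore consists
of a $\kappa(v)$-point of $U'$ and a $\kappa(v)$-point $p$ of $\Pi_U$. So $p$
is anchored over $\kappa(v)$, and the row is centred at $\{p\}$. By
Lemma~\ref{lem:idle}, a move of type $(0,1)$ makes it simple at $p$.

Now let $v\in\Sigma$. The space $\Theta$ is $v$-adically bounded. So
$b^{-Nmn}h_0|_{\Pi_K}$ tends $v$-adically to $g^{mn}|_{\Pi_K}$ as $N\to\infty$,
uniformly in $\theta$. For large $N$, a move of type $(0,1)$ therefore replaces
$h_0$ by a form so close to $g^{mn}$ that the row becomes free at $v$.

Being free and being simple are open conditions. It remains to apply
Proposition~\ref{prop:approx} to the set $\Sigma\cup T$.
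\end{proof}

\begin{proposition}\label{prop:row}
For a suitable very ample line bundle on $F$, there is a row $h$ which is good
at every place $v$, with a weight $w_v$ that is zero for all but finitely many
$v$. Moreover, at one place $v_0$ the entry $w_{v_0,0}$ can be chosen
arbitrarily large while the other entries stay fixed.
\end{proposition}

\begin{proof}
Let $d\geq2$, and take $h$ and $T$ as in Lemma~\ref{lem:start}. Suppose that
$T$ contains a place $v$. By Theorem~\ref{thm:local}, a finite sequence of
moves over $K_v$ removes the common zero over $v$. At each other place of $T$,
Lemma~\ref{lem:idle} provides moves of the same types which keep the row
simple. The result of a move depends continuously on the row to which it is
applied. So we can approximate these moves one after another by
Proposition~\ref{prop:approx}. We obtain a row which has the properties of
Lemma~\ref{lem:start} for the set $T\setminus\{v\}$. By induction we reach a
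row with prime entries which is good everywhere. The claims about weights
follow from Lemma~\ref{lem:free}.

If $d=1$, then $F$ is a smooth conic $z^2=ax^2+by^2$, and we take the row
$(x,y)$. We may replace $b$ by any non-zero value $b+a\lambda^2$ of the binary
form, after a change of coordinates. Choose $\lambda_0\in K^*$ with
$b/(a\lambda_0^2)\notin\kk$, and put $\lambda=c\lambda_0$ for a general
$c\in\kk$. Then $b+a\lambda^2$ has a simple zero at some place. So we may
assume that $v_0(b)=1$ for a place $v_0$. For all large integers $N$, the Gauss
valuation of weight $(N,0)$ at $v_0$ gives $ax^2+by^2$ the value $1$. Hence it
ramifies in the quadratic extension $\KK/K(x,y)$.

At the other places take $w_v=(-v(a)/2,-v(b)/2)$. After adjoining $\sqrt a$ and
$\sqrt b$ to $K$, the reduction of $ax^2+by^2$ is a sum of the squares of two
independent variables, which is not a square. So $ax^2+by^2$ is not a square in
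the completion of $K(x,y)$, and the extension of the Gauss valuation is unique.
\end{proof}

\begin{theorem}\label{thm:cover}
In Setting~\ref{setting}, let $Z$ be $\QQ$-factorial. Then there are Cartier
divisors $D_1,\dots,D_d$ on $Z$, a normal variety $Y$ birational to $X$ over
$Z$, and a finite surjective morphism over $Z$
\[
\pi\colon Y\longrightarrow P=\Proj_Z\Sym\big(\OO\oplus\OO(-D_1)\oplus\dots\oplus\OO(-D_d)\big)
\]
such that the fibre of $Y$ over every place is irreducible and
$\pi^*\colon\Cl(P)_\QQ\to\Cl(Y)_\QQ$ is bijective. If $Z$ has rank one, the
$D_i$ can be chosen linearly equivalent to positive multiples of one very ample
divisor.
\end{theorem}

\begin{proof}
Take $h$ and $w_v$ as in Proposition~\ref{prop:row}. By
Lemma~\ref{lem:gauss}(1) we may replace the $h_i$ by powers. So we can assume
that they have the same degree, that all weights are integral, and that the
divisors
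\[
D_i=\sum_v(w_{v,0}-w_{v,i})\,v
\]
are Cartier. If $Z$ has rank one, we take $w_{v_0,0}$ so large that all $D_i$
are ample. A further common power then gives the last claim.

The row defines a finite morphism $F\to\PP^d_K$ with affine coordinates
$y_i=h_i/h_0$. We identify $\PP^d_K$ with the generic fibre of $P$ as follows.
Over an open set on which $D_i=\dv\gamma_i$, the affine coordinates of $P$ are
the $\gamma_iy_i$. Let $Y$ be the normalisation of $P$ in $K(F)$. Its generic
fibre over $Z$ is $F$.

The valuation of the fibre $P_v$ is the restriction to $K(y)$ of the Gauss
valuation of weight $w_v$. Its extensions to $K(F)$ correspond to the
components of $Y_v$. Take such an extension. Extend it to $K(F)(h_0)$ as a
Gauss valuation in which $h_0$ has weight $w_{v,0}$, and then further to $\KK$.
On $K(h)=K(y)(h_0)$ the result is the Gauss valuation of weight $w_v$. As $h$
is good, the result is unique. Hence $Y_v$ is irreducible.

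By Lemma~\ref{lem:mfs}, the space $\Cl(Y)_\QQ$ is spanned by $\pi^*\OO_P(1)$
and the prime divisors which do not dominate $Z$. Since $Y\to Z$ is
equidimensional, these divisors are the closures of the $Y_v$. Each of them is
a rational multiple of the pullback of $v$. So $\pi^*$ is surjective. It is
injective because $\pi$ is finite.
\end{proof}

\subsection{Rationally connected fibrations}

\begin{theorem}\label{thm:main}
Let $X\dashrightarrow Z$ be a rationally connected fibration with $\dim X>0$.
\begin{enumerate}
\item If $Z$ is birational to a Mori dream space, then so is $X$.
\item If $Z$ is a point or is birational to a variety of rank one, then $X$ is
birational to a variety of rank one.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $\dim X-\dim Z$, the value zero being trivial. Replace $Z$
by its given model, and $X$ by a smooth projective model mapping to $Z$. By
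Proposition~\ref{prop:mmp} we may then replace $X$ by a Mori fibre space
$X\to Z'$ over $Z$. The map $X\to Z'$ is a rationally connected fibration by
\cite{Zhang}. So is $Z'\to Z$, since its generic fibre is dominated by that of
$X\to Z$. If $\dim Z'>\dim Z$, we apply the induction hypothesis first to
$Z'\to Z$ and then to $X\to Z'$. Otherwise $Z'\to Z$ is birational. If $Z$ is a
point, then $X$ itself has rank one. In the remaining case we are in
Setting~\ref{setting}, and we take $\pi\colon Y\to P$ as in
Theorem~\ref{thm:cover}.

A normal projective variety has finitely generated class group if and only if
its smooth projective models have trivial Albanese variety. A rationally
connected fibration does not change the Albanese variety. So $\Cl(Y)$ is
finitely generated. Since $P$ is a Mori dream space, Lemma~\ref{lem:finite}
proves (1).

For (2), we have $D_i\sim b_iG$ with $b_i>0$ and $G$ very ample. Let
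$R=\bigoplus_{m\geq0}H^0(Z,mG)$, and consider the weighted cone
\[
P'=\Proj R[\eta_1,\dots,\eta_d],\qquad\deg\eta_i=b_i .
\]
Its vertex $V(R_+)$ has codimension $\dim Z+1\geq2$. The complement of the
vertex is the vector bundle $P^\circ=\Spec_Z\Sym\bigoplus_i\OO(-D_i)$, which is
also the complement of the hyperplane at infinity in $P$. Let $Y'$ be the
normalisation of $P'$ in the function field of $Y$. It is projective, and it
contains $Y^\circ=\pi^{-1}(P^\circ)$ with a complement of codimension at least
two. Hence $\Cl(Y')=\Cl(Y^\circ)$. Now $\Cl(Y)$ has rank two, and
$Y\setminus Y^\circ$ is a non-zero effective divisor. So $\Cl(Y')$ is finitely
generated of rank at most one. It contains an ample class, so the rank is one.
\end{proof}

\begin{corollary}\label{cor:rc}
Let $X$ be a rationally connected variety of positive dimension. Then $X$ is
birational to a Mori dream space of Picard number one. In particular, $X$ is
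birational to $\Proj R$ for a finitely generated normal graded domain $R$ with
$R_0=\kk$ and finite divisor class group.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(2) there is a model $Y$ of rank one. Let $R$ be the
ring of sections of a very ample line bundle $L$ on $Y$. Then
$\Cl(R)=\Cl(Y)/\ZZ L$ is finite.
\end{proof}

\begin{thebibliography}{CMPT}

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem[CG]{CG} P.~Cascini, Y.~Gongyo,
\emph{On the anti-canonical ring and varieties of Fano type},
Saitama Math. J. 30 (2013).

\bibitem[CMPT]{CMPT} T.~Chinburg, L.~Moret-Bailly, G.~Pappas, M.~J.~Taylor,
\emph{Finite morphisms to projective space and capacity theory},
J. Reine Angew. Math. 727 (2017).

\bibitem[FM]{FM} C.~Fontanari, D.~Martinelli,
\emph{A remark on rationally connected varieties and Mori dream spaces},
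arXiv:1706.05200.

\bibitem[GLL]{GLL} O.~Gabber, Q.~Liu, D.~Lorenzini,
\emph{Hypersurfaces in projective schemes and a moving lemma},
Duke Math. J. 164 (2015).

\bibitem[GMP]{GMP} B.~Green, M.~Matignon, F.~Pop,
\emph{On valued function fields I}, Manuscripta Math. 65 (1989).

\bibitem[HM]{HM} A.~Hochenegger, E.~Martinengo,
\emph{Mori dream stacks}, Math. Z. 280 (2015).

\bibitem[HK]{HK} Y.~Hu, S.~Keel,
\emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[Jo]{Jouanolou} J.-P.~Jouanolou,
\emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem[Ko1]{Kollar} J.~Koll\'ar,
\emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ko2]{KollarCY} J.~Koll\'ar,
\emph{Conic bundles that are not birational to numerical Calabi--Yau pairs},
\'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori,
\emph{Birational geometry of algebraic varieties},
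Cambridge University Press, 1998.

\bibitem[Kr]{Krylov} I.~Krylov,
\emph{Rationally connected non-Fano type varieties},
Eur. J. Math. 4 (2018), arXiv:1406.3752.

\bibitem[Ot]{Ottem} J.~C.~Ottem,
\emph{Birational geometry of hypersurfaces in products of projective spaces},
Math. Z. 280 (2015).

\bibitem[PS]{PS} C.~Peskine, L.~Szpiro,
\emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974).

\bibitem[Su]{Suslin} A.~A.~Suslin,
\emph{On stably free modules}, Mat. Sb. 102 (1977).

\bibitem[Xu]{Xu} Z.~Xu,
\emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Zh]{Zhang} Q.~Zhang,
\emph{Rational connectedness of log $\QQ$-Fano varieties},
J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
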